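\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\left\langle #1\right\rangle_T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator*{\osc}{osc}

\title{On compressible Euler flows with an interior vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of the isentropic Euler equations with a vacuum point are known to blow up under symmetry or compression assumptions. We show that when the gas is periodic, or at rest with positive density at infinity, the vacuum alone is enough. In every dimension, every smooth irrotational flow whose density vanishes at one point breaks down in finite time. On $\R^d$ the same holds for potential flows around cavities of any shape, including those with a physical vacuum boundary. In two dimensions, for adiabatic exponents $3/2<\gamma\le 3$, we replace irrotationality by the boundedness of the potential vorticity. This covers the shallow water equations, and the statement is false for $\gamma>3$. No smallness, symmetry, or sign condition is imposed on the data.
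\end{abstract}

\maketitle

\section{Introduction}

Deciding which smooth motions of a gas develop singularities is one of the oldest problems in the theory of hyperbolic equations. In more than one dimension, Sideris \cite{Sideris85} proved breakdown under integral sign conditions on the data. Shocks were later described for suitable compressive data \cite{ChristodoulouMiao,LukSpeck,BSV}, and smooth implosions were constructed in \cite{MRRS}. Very recently, Klainerman, Wang, Yang, and Yu \cite{KWYY} proved that all sufficiently small, compactly supported, irrotational perturbations of a constant state in three dimensions form shocks. For large data much less is known without assumptions which single out a blowup scenario.

In this paper we study the isentropic Euler equations
\begin{equation}\label{eq:Euler}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=0,\qquad p=\rho^\gamma/\gamma,
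\end{equation}
with $\gamma>1$, on the torus $\T^d=\R^d/\mathbb Z^d$, or on $\R^d$ with $(\rho,u)\to(1,0)$ at infinity. The sound speed, the enthalpy, and the Bernoulli function are
\[
c=\rho^{(\gamma-1)/2},\qquad h=\frac{c^2}{\gamma-1},\qquad b=h+\frac{|u|^2}{2}.
\]
For $d=\gamma=2$ these are the shallow water equations. We ask whether a vacuum which is surrounded by gas can survive in a classical solution for all time. Pressure pushes the gas into the hole, but a classical solution transports the hole and cannot fill it. On the other hand, a vortex can hold a hole open forever, so the answer has to involve the vorticity.

We first recall what is known about \eqref{eq:Euler} with vacuum. Local solutions with a smooth sound speed were obtained in \cite{MUK,Chemin}. The local theory for a physical vacuum boundary, where $h$ vanishes like the distance, is due to \cite{CoutandShkoller,JangMasmoudi,IfrimTataru}. Most global results concern gas surrounded by vacuum. There, smooth compactly supported solutions blow up \cite{MUK,LiuYang}, while expanding flows may be global \cite{Grassin,HadzicJang}.

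For vacuum surrounded by gas, the results we know of impose a structure on the data. Chae and Ha \cite{ChaeHa} assume that the initial velocity is compressive at a vacuum point. Lei, Du, and Zhang \cite{LDZ}, whose work is the closest to ours, use a weighted moment centered at the vacuum point. They need radial symmetry and an integral condition on the data, but allow a vacuum at infinity, which we do not. Jang, Liu, and Masmoudi \cite{JLM} describe gradient blowup at a vacuum point in one dimension, for a finite codimension set of data. Collapsing cavities have been studied among radial self-similar flows \cite{Hunter,JenssenTsikkou}.

We prove three breakdown results, cf.~Theorems~\ref{thm:cavity}, \ref{thm:Riccati}, and~\ref{thm:PV}. In each of them the data may be of any size and shape, and the vacuum set may be a single point.
\begin{enumerate}
\item In Section~\ref{sec:action} we show that a potential flow on $\R^d$ with a nonempty vacuum set cannot keep a Lipschitz velocity for all time, and we bound its lifespan explicitly. Nothing is assumed about the rate at which $\rho$ vanishes, so physical vacuum cavities are included. The proof uses Bernoulli's law
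\[
\partial_t\phi+\tfrac12|\nabla\phi|^2=-h\le0
\]
as a Hamilton--Jacobi inequality. Vacuum particles saturate it, and are thus forced to minimize the action. A family of straight lines through the gas eventually does better.

\item In Section~\ref{sec:Riccati} we show that smooth irrotational flows with a vacuum point blow up on $\T^d$ and on $\R^d$, within a time which depends only on the mass and the energy. It suffices that the vorticity remains bounded by a multiple of the sound speed. A weighted average $F$ of the radial velocity around a vacuum particle obeys
\[
F'\le-\tfrac12F^2-\delta,\qquad \delta>0 .
\]
For potential flows $F$ is a weighted average of $\phi(x)-\phi(0)$. Functionals of this type, closed into a Riccati inequality by Cauchy--Schwarz, were used for one-dimensional nonlocal transport equations by C\'ordoba, C\'ordoba, and Fontelos \cite{CCF} and by Silvestre and Vicol \cite[Section 4]{SilvestreVicol}.

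\item In Section~\ref{sec:averages} we allow vorticity of any size. For $d=2$ and $3/2<\gamma\le3$, a smooth flow with a vacuum point blows up whenever its initial potential vorticity $\omega_0/\rho_0$ is bounded. The difficulty is that there is no a priori bound on the density. We show that the long time averages of a global solution would satisfy
\[
\overline{\rho|u|}\,(B_\ell)\le C\,\ell^{-(3-\gamma)/\gamma}\;\overline b\,(B_{2\ell})
\]
on all small balls, using the compensated integrability theorem of Serre \cite{Serre}. A unique continuation argument started at the vacuum particle then gives $\overline b=0$, which is absurd.
\end{enumerate}
In Section~\ref{sec:vorticity} we show that the bound $\gamma\le3$ in the last result is sharp. For $1<\gamma\le3/2$ we only obtain blowup in finite or infinite time. Our arguments are by contradiction, and do not locate or describe the first singularity.

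\section{Preliminaries}

\subsection{Data and solutions}
Let $\mathcal D$ denote $\T^d$ or $\R^d$, with $d\ge1$. We regard functions on $\T^d$ as periodic functions on $\R^d$. Balls are open. Set
\[
E=\int_{\mathcal D}\Big(\tfrac12\rho_0|u_0|^2+\Pi(\rho_0)\Big)\dd x,\qquad \Pi(\rho)=\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma(\gamma-1)}\ge0 .
\]
Throughout the paper we assume the following about the data.
\begin{itemize}
\item On $\R^d$: $(\rho_0,u_0)\to(1,0)$ as $|x|\to\infty$, and $E<\infty$.
\item On $\T^d$: the mass $M=\int_{\T^d}\rho_0\dd x$ is positive.
\end{itemize}
We write $G=\{(t,x):\rho>0\}$ for the gas region and $V_t=\{x:\rho(t,x)=0\}$ for the vacuum set. In $G$ the momentum equation reads
\begin{equation}\label{eq:velocity}
\partial_tu+u\cdot\nabla u+\nabla h=0 .
\end{equation}

\begin{definition}
A pair $(\rho,u)$ on $[0,T)\times\mathcal D$ is a \emph{Lipschitz solution} if $\rho\ge0$ is continuous, $u$ is locally Lipschitz, both are bounded on $[0,T']\times\mathcal D$ for every $T'<T$, and in $G$ they are $C^1$ and solve \eqref{eq:Euler}.

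It is a \emph{regular solution} if, in addition, $(c,u)$ is $C^1$ everywhere, with first derivatives bounded on each $[0,T']\times\mathcal D$, and \eqref{eq:velocity} holds everywhere.
\end{definition}

In a Lipschitz solution no equation is imposed on $u$ inside the vacuum. A solution of the vacuum free boundary problem whose velocity is Lipschitz up to an embedded boundary becomes a Lipschitz solution upon extending $u$.

Regular solutions are those of \cite{MUK,Chemin}. In the variables $(c,u)$ the system is symmetrizable hyperbolic. Hence data with $c_0\ge0$ and $(c_0-1,u_0)\in H^s$, $s>1+d/2$, launch a regular solution, which continues as long as $\|\nabla(c,u)\|_{L^\infty}$ is integrable in time. For such data, Theorems~\ref{thm:Riccati} and~\ref{thm:PV} therefore assert gradient blowup.

\subsection{Transport}
Let $X(t,a)$ be the flow of $u$. For a Lipschitz solution each $X(t,\cdot)$ is a homeomorphism. Along a trajectory in $G$ we have $\frac{\dd}{\dd t}\log\rho=-\dv u$, which is bounded on compact time intervals. Thus trajectories neither enter nor leave $G$, and $V_t=X(t,V_0)$.

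By \eqref{eq:velocity}, the time derivative of $(\nabla_aX)^{\top}u(t,X)$ is $\nabla_a[(\frac12|u|^2-h)(t,X)]$. This gives Weber's formula
\begin{equation}\label{eq:Weber}
(\nabla_aX)^{\top}u(t,X)=u_0(a)+\nabla_a\int_0^t\big(\tfrac12|u|^2-h\big)(s,X(s,a))\dd s .
\end{equation}
It holds for $a\notin V_0$, and for all $a$ if the solution is regular.

Let $\Omega_{ij}=\partial_ju_i-\partial_iu_j$, and let $|\Omega|$ be the operator norm. For regular solutions, the curl of \eqref{eq:Weber} in the sense of distributions is Cauchy's formula $(\nabla_aX)^\top\Omega(t,X)\nabla_aX=\Omega_0$. So irrotational data remain irrotational. When $d=2$ and $\omega=\partial_1u_2-\partial_2u_1$, both $\omega(t,X)\det\nabla_aX$ and $\rho(t,X)\det\nabla_aX$ are constant in time. Therefore
\begin{equation}\label{eq:PV}
|\omega_0|\le\Lambda\rho_0\quad\Longrightarrow\quad|\omega|\le\Lambda\rho\ \text{ for all time.}
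\end{equation}

\subsection{Consequences of the energy}

\begin{lemma}\label{lem:energy}
The energy of a Lipschitz solution never exceeds $E$. On $\T^d$ the mass is conserved.
\end{lemma}

\begin{proof}
Let $\mathcal E=\frac12\rho|u|^2+\Pi(\rho)$ and $q=\mathcal E-1/\gamma$, so that $q=O(\rho)$. In $G$ we have
\[
\partial_tq+\dv Q=0,\qquad Q=(q+p)u=\rho u\big(\tfrac12|u|^2+h-\tfrac1{\gamma-1}\big).
\]
Take a smooth $\vartheta$ which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Then, in the whole space,
\[
\partial_t\big(\vartheta(\rho/\eps)q\big)+\dv\big(\vartheta(\rho/\eps)Q\big)=-q\,\frac\rho\eps\,\vartheta'(\rho/\eps)\dv u+u\cdot\nabla\int_0^\rho p(s)\vartheta'(s/\eps)\frac{\dd s}{\eps}.
\]
The first term on the right is locally $O(\eps)$. The last integral is $O(\eps^\gamma)$, and $u$ is locally Lipschitz. So the right side tends to zero in distributions, and $\partial_t\mathcal E+\dv Q=0$ across the vacuum. The mass equation is treated in the same way. This settles the periodic case.

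On $[0,T']\times\R^d$ the solution is bounded, and hence $|Q|\le C\mathcal E$. Testing with $\exp(-\eps\sqrt{1+|x|^2})$, using Gr\"onwall's inequality, and letting $\eps\to0$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:bounds}
For a Lipschitz solution there are $C,R_*,\delta_*>0$, depending only on $d,\gamma,E$ (and $M$ on $\T^d$), such that for all $t$ and $x$
\begin{equation}\label{eq:bounds}
\int_{B_1(x)}\big(\rho|u|^2+\rho^\gamma\big)\le C,\qquad\int_{B_{R_*}(x)}h\ge\delta_* .
\end{equation}
On $\R^d$, the average of $h(t,\cdot)$ over any ball of volume at least $2E/\Pi(1/2)$ is at least $h_*:=2^{-\gamma}/(\gamma-1)$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:energy} and $\rho^\gamma\le C(1+\Pi(\rho))$. On $\R^d$, the set $\{\rho\le1/2\}$ has measure at most $E/\Pi(1/2)$, and $h\ge2h_*$ outside of it. On $\T^d$, the integral of $\rho^{\gamma-1}$ is bounded below by Jensen's inequality if $\gamma\ge2$. If $\gamma<2$ we use instead H\"older's inequality $M\le(\int\rho^{\gamma-1})^{\gamma-1}(\int\rho^\gamma)^{2-\gamma}$.
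\end{proof}

\section{Singularity formation via least action}\label{sec:action}

In this section $\mathcal D=\R^d$. We say that the data are \emph{potential} if there is a continuous function $\phi_0$ on $\R^d$ with $\nabla\phi_0=u_0$ outside $V_0$. This is always the case when $d=1$, or when $u_0$ is curl free on $\R^d$. Since $\rho_0\to1$ and $u_0\to0$ at infinity, $V_0$ is compact and $\phi_0(x)=o(|x|)$.

We define a continuous function $\phi$, in the gas and in the vacuum, by
\begin{equation}\label{eq:phi}
\phi(t,X(t,a))=\phi_0(a)+\int_0^t\big(\tfrac12|u|^2-h\big)(s,X(s,a))\dd s .
\end{equation}
The next lemma is the comparison with straight lines which underlies the Hopf--Lax formula.

\begin{lemma}\label{lem:action}
Consider a Lipschitz solution with potential data, and let $\xi(s)=y+sv$. Assume that $\xi(s)\notin V_s$ for $0\le s<\tau$, and that $\xi(\tau)=X(\tau,a)$ for some $a\in V_0$, where $\tau>0$. Then
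\begin{equation}\label{eq:action}
\int_0^\tau h(s,\xi(s))\dd s+\frac{|y-a|^2}{2\tau}\le\phi_0(y)-\phi_0(a)-v\cdot(y-a).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:Weber} and \eqref{eq:phi}, $\phi$ is $C^1$ in $G$, with $\nabla\phi=u$ and $\partial_t\phi=-b$. For $s<\tau$ we thus have
\[
\frac{\dd}{\dd s}\phi(s,\xi(s))=v\cdot u-\tfrac12|u|^2-h\le\tfrac12|v|^2-h .
\]
On the other hand, $h$ vanishes along the trajectory of $a$. By \eqref{eq:phi} and Cauchy--Schwarz,
\[
\phi(\tau,\xi(\tau))\ge\phi_0(a)+\frac{|y+\tau v-a|^2}{2\tau}=\phi_0(a)+\frac{|y-a|^2}{2\tau}+v\cdot(y-a)+\frac\tau2|v|^2 .
\]
Comparing the two bounds on $\phi(\tau,\xi(\tau))$ gives \eqref{eq:action}.
\end{proof}

\begin{theorem}\label{thm:cavity}
Let $d\ge1$ and $\gamma>1$. No Lipschitz solution on $\R^d$ with potential data and $V_0\neq\emptyset$ is global in time. More precisely, let $r$ be such that
\begin{equation}\label{eq:r}
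V_0\subset B_r(0),\qquad|B_{r/2}|\ge\frac{2E}{\Pi(1/2)},\qquad\osc_{B_{4r}(0)}\phi_0\le r\sqrt{h_*/8},
\end{equation}
which holds for all large $r$. Then the lifespan is at most $60\,r/\sqrt{h_*}$.
\end{theorem}

\begin{proof}
Let the solution exist on $[0,T]$. Pick a point $Y\in V_T$, and a unit vector $\nu$ with $Y=|Y|\nu$. For $y\in B_r(3r\nu)$ consider the line
\[
\xi_y(s)=y+s\,\frac{Y-y}{T}.
\]
It starts in the gas and ends in the vacuum. Let $\tau(y)\in(0,T]$ be the first time at which it meets the vacuum, and let $a\in V_0$ be the label of the particle that it meets.

We have $|y|\le4r$, $r\le|y-a|\le5r$, and $\nu\cdot(y-a)\ge0$. The last inequality removes the dependence on $Y$, over which we have no control:
\[
-\frac{Y-y}{T}\cdot(y-a)\le\frac{y\cdot(y-a)}{T}\le\frac{20r^2}{T}.
\]
Lemma~\ref{lem:action} then yields
\begin{equation}\label{eq:A}
\int_0^{\tau(y)}h(s,\xi_y(s))\dd s+\frac{r^2}{2\tau(y)}\le A:=r\sqrt{h_*/8}+\frac{20r^2}{T}.
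\end{equation}
In particular $\tau(y)\ge t_1:=r^2/(2A)$ for every $y$. Note that $t_1\le T/40$.

For $s\le t_1$, the map $y\mapsto\xi_y(s)$ is a dilation of $B_r(3r\nu)$ onto a ball of radius at least $r/2$. By Lemma~\ref{lem:bounds}, the average of $h(s,\xi_y(s))$ with respect to $y$ is at least $h_*$. Averaging \eqref{eq:A} in $y$ we obtain $h_*t_1\le A$, that is, $A\ge r\sqrt{h_*/2}$. Hence $20r^2/T\ge r\sqrt{h_*/8}$, and $T\le20\sqrt8\,r/\sqrt{h_*}$.
\end{proof}

\begin{remark}
For a cavity with a free boundary, the theorem says that the velocity cannot remain bounded and Lipschitz on the gas region, with respect to the Euclidean distance. The failure may be a shock in the gas, a singularity of the boundary, or a collision of the boundary with itself. For a gas released from rest around a cavity of diameter $R$, with $E\le CR^d$, it occurs within a constant multiple of the time that sound needs to travel the distance $R$.
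\end{remark}

\section{Singularity formation via a Riccati inequality}\label{sec:Riccati}

From now on we consider regular solutions, on $\T^d$ or $\R^d$. For these, \eqref{eq:velocity} takes the form
\begin{equation}\label{eq:Lamb}
\partial_tu+\nabla b+\Omega u=0 .
\end{equation}
Since $h$ is $C^1$ and nonnegative, its gradient vanishes in the vacuum. By \eqref{eq:velocity}, vacuum particles move with constant velocity. If $V_0\neq\emptyset$, after a Galilean transformation we may thus assume that
\begin{equation}\label{eq:frame}
\rho(t,0)=0,\qquad u(t,0)=0\qquad\text{for all }t .
\end{equation}
This change of frame preserves $\Omega$, as well as the bounds \eqref{eq:bounds}. The constants $R_*$ and $\delta_*$ are unchanged, while $C$ now also depends on the velocity of the chosen particle.

Write $x=r\theta$ with $|\theta|=1$, and let $\dd\mu=|\mathbb S^{d-1}|^{-1}|x|^{1-d}\dd x$. This measure is the product of $\dd r$ and the normalized measure on the sphere. Given a locally integrable function $k\ge1$ on $[0,\infty)$, set
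\begin{equation}\label{eq:F}
\eta(r)=\exp\Big(-\int_0^rk\Big),\qquad F(t)=\int_{\R^d}\eta\;u\cdot\theta\dd\mu .
\end{equation}

\begin{lemma}\label{lem:F}
Every regular solution satisfies $F^2\le\int\eta|u|^2\dd\mu$ and
\begin{equation}\label{eq:Fdot}
F'=b(t,0)-\int k\eta\,b\dd\mu-\int\eta\;\theta\cdot\Omega u\dd\mu .
\end{equation}
\end{lemma}

\begin{proof}
The inequality is Cauchy--Schwarz, since $\int\eta\dd\mu\le1$. For \eqref{eq:Fdot}, multiply \eqref{eq:Lamb} by $\eta\theta$ and use on each ray that $\int_0^\infty\eta\,\partial_rb\dd r=-b(t,0)+\int_0^\infty k\eta\,b\dd r$.
\end{proof}

\begin{theorem}\label{thm:Riccati}
Let $d\ge1$ and $\gamma>1$. Consider a regular solution on $[0,T)\times\mathcal D$ with $V_0\neq\emptyset$, and assume that $|\Omega|\le\Lambda c$ on this set. Then
\[
T\le Ce^{C\Lambda},
\]
where $C$ depends only on $d,\gamma,E$ (and $M$ on $\T^d$). In particular, every irrotational regular solution with a vacuum point has lifespan at most $C$.
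\end{theorem}

\begin{proof}
We work in the frame \eqref{eq:frame}, so that $b(t,0)=0$. We have $|\Omega u|\le\Lambda c|u|\le\Lambda'b$, with $\Lambda'=\Lambda\sqrt{(\gamma-1)/2}$. Choose $k\equiv1+\Lambda'$. By Lemma~\ref{lem:F} and \eqref{eq:bounds},
\[
F'\le-\int\eta\big(\tfrac12|u|^2+h\big)\dd\mu\le-\tfrac12F^2-\delta,\qquad\delta=\frac{\delta_*\,e^{-(1+\Lambda')R_*}}{|\mathbb S^{d-1}|\,R_*^{d-1}} .
\]
Therefore $\arctan(F/\sqrt{2\delta})$ decreases at a rate of at least $\sqrt{\delta/2}$. It follows that $T\le\pi\sqrt{2/\delta}$, whatever the value of $F(0)$.
\end{proof}

\begin{remark}
The proof also applies to some data with strictly positive density. Assume that $u_0$ is irrotational and that $(\rho_0,u_0)=(\eps,0)$ on $B_{r_0}(0)$. By the finite speed of propagation \cite{Sideris85}, $b(t,0)=h(\eps)$ for $t<r_0/c(\eps)$. If $h(\eps)\le\delta/2$, then \eqref{eq:Fdot} gives $F'\le-\frac12(F^2+\delta)$ on this interval. Hence the lifespan is at most $2\pi/\sqrt\delta$, as soon as this number is smaller than $r_0/c(\eps)$. Both conditions hold when $\eps$ is small in terms of $r_0$ and the bounds on mass and energy.
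\end{remark}

\section{Singularity formation via time averages}\label{sec:averages}

The assumption on $\Omega$ in Theorem~\ref{thm:Riccati} is in general not propagated by the flow. The bound \eqref{eq:PV} is propagated, and this section shows that it suffices.

\begin{theorem}\label{thm:PV}
Let $d=2$ and $3/2<\gamma\le3$. Assume that $V_0\neq\emptyset$, and that $|\omega_0|\le\Lambda\rho_0$ for some $\Lambda<\infty$. Then there is no global in time regular solution, on either $\T^2$ or $\R^2$.
\end{theorem}

Assume by contradiction that a global regular solution exists, and pass to the frame \eqref{eq:frame}. Since $\gamma\le3$, the density $\rho=c^{2/(\gamma-1)}$ is $C^1$, and \eqref{eq:Euler} holds classically everywhere. We set
\[
e=\rho|u|^2+\rho^\gamma,\qquad j=\rho|u|,\qquad P=\rho^\gamma,\qquad \alpha=\frac{3-\gamma}{\gamma}\in[0,1).
\]
By \eqref{eq:bounds}, the integrals of $e$ and $j$ over unit balls are uniformly bounded. Constants denoted by $C$ depend only on this bound, on $\Lambda$, and on $\gamma$.

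We use the time averages
\[
\av f=\frac3T\int_0^T\Big(1-\frac tT\Big)^2f(t)\dd t .
\]
Integration by parts and Cauchy--Schwarz give
\begin{equation}\label{eq:avder}
\big|\av{f'}\big|\le\frac4T\Big(|f(0)|+\av{f^2}^{1/2}\Big).
\end{equation}

\subsection{The averaged radial inequality}
We first check that the flux of mass around the origin does not concentrate there. This follows from the classical Morawetz multiplier.

\begin{lemma}\label{lem:Morawetz}
For $\eps\le1$ and $T\ge1$ we have
\[
\av{\int_{B_\eps(0)}\frac{\rho|u\cdot\theta^\perp|}{|x|}\dd x}\le C\eps^{(\gamma-1)/(2\gamma)} .
\]
\end{lemma}

\begin{proof}
Let $\chi(r)\ge0$ be smooth, equal to $1$ on $[0,1]$, and supported in $[0,2]$. The vector field $\chi\theta$ belongs to $W^{1,1}\cap L^\infty$. Testing the momentum equation with it gives
\[
\frac{\dd}{\dd t}\int\chi\rho\,u\cdot\theta\dd x=\int\frac{\chi}{|x|}\big(\rho|u\cdot\theta^\perp|^2+p\big)\dd x+\int\chi'\big(\rho|u\cdot\theta|^2+p\big)\dd x .
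\]
The first and last integrals are bounded uniformly in time. By \eqref{eq:avder}, the average of the middle one is at most $C$. H\"older's inequality now bounds the average of $\int_{B_\eps}\rho/|x|$ by $C\eps^{1-1/\gamma}$, and we conclude by Cauchy--Schwarz.
\end{proof}

For $K\ge1$ we take in \eqref{eq:F}
\begin{equation}\label{eq:k}
k(r)=K(1+r^{-\alpha}),
\end{equation}
which is locally integrable because $\gamma>3/2$. Let
\[
N(t)=\int k\eta\,b\dd\mu,\qquad J(t)=\int\eta\,\rho|u\cdot\theta^\perp|\dd\mu .
\]
We have $|\theta\cdot\Omega u|=|\omega|\,|u\cdot\theta^\perp|$. So Lemma~\ref{lem:F} and \eqref{eq:PV} give $N\le-F'+\Lambda J$ and $F^2\le2N$. By \eqref{eq:avder},
\begin{equation}\label{eq:NJ}
\av N\le\frac4T\Big(|F(0)|+\sqrt2\av N^{1/2}\Big)+\Lambda\av J .
\end{equation}
The averages $\av J$ are bounded for $T\ge1$, by Lemma~\ref{lem:Morawetz} and the exponential decay of $\eta$. Hence so are the averages $\av N$. In particular, $\av b$ is bounded in $L^1_{\rm loc}(\R^2)$.

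We may thus fix a sequence $T_n\to\infty$, independent of $K$, along which the averages of $b$, $j$, $P$, and $e$ converge weakly-$*$ to nonnegative Radon measures $\overline b$, $\overline j$, $\overline P$, and $\overline e$. All limits below are taken along this sequence.

\begin{lemma}\label{lem:radial}
For every $K\ge1$,
\[
0<\int_{x\neq0}\frac{k\eta}{|x|}\dd\overline b<\infty\qquad\text{and}\qquad\int_{x\neq0}\frac{k\eta}{|x|}\dd\overline b\le\Lambda\int_{x\neq0}\frac{\eta}{|x|}\dd\overline j .
\]
\end{lemma}

\begin{proof}
The first integral is positive by the second bound in \eqref{eq:bounds}, applied to a ball far from the origin. By lower semicontinuity it is at most $2\pi\liminf\av N$, which is finite. By \eqref{eq:NJ} it is also at most $2\pi\Lambda\limsup\av J$.

The regions $|x|<\eps$ and $|x|>1/\eps$ contribute to $\av J$ an amount which tends to zero with $\eps$, uniformly in $T\ge1$. On the remaining compact annulus we bound $\rho|u\cdot\theta^\perp|$ by $j$ and pass to the limit.
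\end{proof}

\subsection{A local bound for the momentum}
If the density were bounded, we would have $j\le Cb$ pointwise. Given a length $\ell$, introduce the density and the sound speed
\[
D=\ell^{-2/\gamma},\qquad W=D^{(\gamma-1)/2}.
\]
The energy allows the density to average $D$ on a ball of radius $\ell$, and we show that larger values are negligible on average in time. Note that
\begin{equation}\label{eq:pointwise}
Wj\le C(Db+e).
\end{equation}
Indeed, if $\rho\le D$ then $Wj=W\rho^{(3-\gamma)/2}c|u|\le Dc|u|$, because $\gamma\le3$. If $\rho>D$ then $Wj\le\rho c|u|\le e/2$.

In the next two lemmas all balls have the same center, which is arbitrary. We use that a weak-$*$ limit $m$ of nonnegative measures $m_n$ satisfies $m(B_\ell)\le\liminf m_n(B_\ell)$ and $\limsup m_n(B_{2\ell})\le m(B_{3\ell})$.

\begin{lemma}\label{lem:pressure}
For $\ell\le1/2$ and $L\ge1$,
\[
\overline P(B_\ell)\le CLD\,\overline b(B_{3\ell})+CL^{-1/2}\,\overline e(B_{3\ell}).
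\]
\end{lemma}

\begin{proof}
Serre's theorem \cite{Serre} states that a compactly supported $C^1$ field $A$ of positive semidefinite symmetric $3\times3$ matrices on $\R^3$ satisfies
\[
\int(\det A)^{1/2}\le C\,\|\Dv A\|_{L^1}^{3/2},
\]
where $\Dv$ is the row-wise divergence. We take $(t,x)$ as variables. Suppose that the time component of $\Dv A$ has $L^1$ norm at most $A_0>0$, and that the spatial components have $L^1$ norm at most $A_1>0$. Applying the theorem to $SA(t/\lambda,x)S$, with $S=\operatorname{diag}(\lambda,1,1)$ and $\lambda=A_1/A_0$, we obtain
\begin{equation}\label{eq:Serre}
\int(\det A)^{1/2}\le CA_0^{1/2}A_1 .
\end{equation}

Let $\tau=\ell/W$ and $t_0\ge\tau$. Let $\Theta\ge0$ be a standard cutoff which equals $1$ on $[t_0,t_0+\tau]\times B_\ell$ and is supported in $Z=[t_0-\tau,t_0+2\tau]\times B_{2\ell}$. We take
\[
A=\Theta\begin{pmatrix}\rho&\rho u^\top\\ \rho u&\rho u\otimes u+pI\end{pmatrix},\qquad\det A=\Theta^3\rho p^2 .
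\]
By \eqref{eq:Euler}, only derivatives of $\Theta$ appear in $\Dv A$. The energy bound and H\"older's inequality give $\int_{B_{2\ell}}\rho\le C\ell^2D$ and $\int_{B_{2\ell}}j\le C\ell D^{1/2}$. Since $\tau D^{1/2}=\ell^2D$, we have
\[
\iint_Z\Big(\frac\rho\tau+\frac j\ell\Big)\le C\ell^2D,\qquad\iint_Z\Big(\frac j\tau+\frac e\ell\Big)=\frac1\ell\iint_Z(Wj+e).
\]
Up to constants, these are admissible values of $A_0$ and $A_1$. Therefore \eqref{eq:Serre} yields
\[
\int_{t_0}^{t_0+\tau}\!\!\int_{B_\ell}\rho^{\gamma+1/2}\le CD^{1/2}\iint_Z(Wj+e).
\]
Multiply this by $(1-t_0/T)_+^2$ and sum over $t_0=\tau,2\tau,\dots$. The weight is nonincreasing and varies by $O(\tau/T)$ across $Z$, while $\int_{B_{2\ell}}(Wj+e)$ is bounded in time. For fixed $\ell$ we thus get, using also \eqref{eq:pointwise},
\[
\av{\int_{B_\ell}\rho^{\gamma+1/2}}\le CD^{1/2}\av{\int_{B_{2\ell}}(Db+e)}+O(1/T).
\]
The lemma follows from the inequality $\rho^\gamma\le(\gamma-1)LD\,h+(LD)^{-1/2}\rho^{\gamma+1/2}$.
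\end{proof}

Next we control the kinetic energy, by testing the mass equation with an approximate velocity potential.

\begin{lemma}\label{lem:kinetic}
For $\ell\le1/2$ and $0<\delta<1$,
\[
\overline e(B_\ell)\le C\,\overline P(B_{3\ell})+\big(\delta+C\ell^{2-3/\gamma}\big)\,\overline e(B_{3\ell})+\frac{CD}{\delta}\,\overline b(B_{3\ell}).
\]
\end{lemma}

\begin{proof}
Let $B=B_{2\ell}$. All norms in this proof are taken over $B$. For $x\in B$, consider the averaged homotopy operator of \cite{IwaniecLutoborski} and the Riesz potential,
\[
\mathcal Hw(x)=\frac1{|B|}\int_B\int_0^1w(y+s(x-y))\cdot(x-y)\dd s\dd y,\qquad\mathcal If(x)=\int_B\frac{|f(z)|}{|x-z|}\dd z .
\]
Polar coordinates around $x$ show that the average of $|f(y+s(x-y))|\,|x-y|$ over $(s,y)$ is at most $C\mathcal If(x)$, as in \cite[Lemma 7.16]{GT}. Let $\phi=\mathcal Hu$, and let $b_B$ be the mean of $b$ over $B$. Differentiating $\phi$, and using \eqref{eq:Lamb} together with $\mathcal H\nabla b=b-b_B$, we find
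\[
\nabla\phi=u-v,\qquad\partial_t\phi=-b+b_B-q,
\]
where $q=\mathcal H(\Omega u)$ and $v$ is the average of $s\,\Omega(y+s(x-y))(x-y)$. By \eqref{eq:PV},
\[
|\phi|\le C\mathcal Iu,\qquad|v|\le C\mathcal I\rho,\qquad|q|\le C\mathcal Ij .
\]

Let $\chi\in C_c^\infty(B)$ equal $1$ on $B_\ell$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/\ell$. The mass equation gives
\[
\frac{\dd}{\dd t}\int\chi\rho\phi=\int\chi\rho\big(\tfrac12|u|^2-h+b_B-q-u\cdot v\big)+\int\rho\phi\,u\cdot\nabla\chi .
\]
Since $b_B\ge0$, we deduce that
\begin{equation}\label{eq:kinetic}
\frac12\int_{B_\ell}\rho|u|^2\le\frac{\dd}{\dd t}\int\chi\rho\phi+C\int_BP+C\int_B\!\int_B\frac{\rho(x)\,j(z)}{|x-z|}\dd x\dd z+\frac C\ell\int_Bj|\phi| .
\end{equation}

For the double integral we use Young's inequality, with the kernel in $L^m(B_{4\ell}(0))$ and $1/m=3(\gamma-1)/(2\gamma)$. Note that $1\le m<2$ precisely when $3/2<\gamma\le3$. The double integral is at most
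\[
C\ell^{2-3/\gamma}\|\rho\|_{L^\gamma}\|j\|_{L^{2\gamma/(\gamma+1)}}\le C\ell^{2-3/\gamma}\|\rho\|_{L^\gamma}^{3/2}\|\sqrt\rho\,u\|_{L^2}\le C\ell^{2-3/\gamma}\int_Be .
\]
In the last step we used that $\frac3{2\gamma}+\frac12\ge1$ and $\int_Be\le C$.

With $\gamma'=\gamma/(\gamma-1)$, Young's inequality also gives $\|\phi\|_{L^{2\gamma'}}\le C\ell^{1/\gamma'}\|u\|_{L^2}$. Hence
\begin{equation}\label{eq:rhophi}
\int_B\rho\phi^2\le\|\rho\|_{L^\gamma}\|\phi\|_{L^{2\gamma'}}^2\le C\ell^2D\int_Bb .
\end{equation}
By Cauchy--Schwarz, the last term in \eqref{eq:kinetic} is therefore at most $\frac\delta2\int_Be+\frac{CD}\delta\int_Bb$.

Finally, \eqref{eq:rhophi} implies that $(\int\chi\rho\phi)^2\le C\int_Bb$, whose time averages are bounded. By \eqref{eq:avder}, the average of the time derivative in \eqref{eq:kinetic} tends to zero. Averaging \eqref{eq:kinetic} and adding $\overline P(B_\ell)$ completes the proof.
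\end{proof}

\begin{proposition}\label{prop:local}
There is $\ell_0>0$ such that for all $x\in\R^2$ and $\ell\le\ell_0$,
\[
\overline j(B_\ell(x))\le C\ell^{-\alpha}\,\overline b(B_{2\ell}(x)).
\]
\end{proposition}

\begin{proof}
Insert Lemma~\ref{lem:pressure}, with radius $3\ell$ and large $L$, into Lemma~\ref{lem:kinetic}. Since $2-3/\gamma>0$, for every $\delta>0$ there are $C_\delta$ and $\ell_\delta>0$ such that
\begin{equation}\label{eq:absorb}
\overline e(B_\ell(y))\le\delta\,\overline e(B_{9\ell}(y))+C_\delta\ell^{-2/\gamma}\,\overline b(B_{9\ell}(y))\qquad\text{for all }y\text{ and all }\ell\le\ell_\delta .
\end{equation}
We absorb the first term on the right by the covering argument of \cite{Simon}. Let $U=B_{2\ell}(x)$ with $\ell\le\ell_\delta$, and set
\[
\Sigma=\sup\big\{r^{2/\gamma}\,\overline e(B_r(y)):B_{2r}(y)\subset U\big\}<\infty .
\]
Each ball $B_r(y)$ in this supremum is covered by an absolute number $n_0$ of balls $B_{r/18}(y_i)$ with $y_i\in B_r(y)$. The balls $B_{r/2}(y_i)$ are again admissible in the supremum. Applying \eqref{eq:absorb} to each $B_{r/18}(y_i)$ we get
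\[
\Sigma\le4n_0\delta\,\Sigma+18^2n_0C_\delta\,\overline b(U).
\]
With $\delta=1/(8n_0)$ and $\ell_0=\ell_\delta$, this shows that $\overline e(B_\ell(x))\le CD\,\overline b(B_{2\ell}(x))$. We conclude by \eqref{eq:pointwise}, since $D/W=\ell^{-\alpha}$.
\end{proof}

\subsection{Unique continuation from the vacuum particle}

\begin{proof}[Proof of Theorem~\ref{thm:PV}]
Let $K\ge\max(1,1/\ell_0)$, let $k$ be given by \eqref{eq:k}, and for $x\neq0$ set
\[
\ell(x)=\tfrac1{10}\min\big(|x|,1/k(|x|)\big)\le\ell_0 .
\]
On $B_{2\ell(x)}(x)$, each of the functions $|\cdot|$, $k$, $\ell$, and $\eta$ is within a factor $2$ of its value at $x$. Choose a maximal disjoint family of balls $B_{\ell(x_i)/10}(x_i)$. Then the balls $B_{\ell(x_i)}(x_i)$ cover $\R^2\setminus\{0\}$, and their doubles have an overlap bounded by an absolute constant. Moreover, since $k\ge K$,
\[
\ell(x)^{-\alpha}\le10\big(|x|^{-\alpha}+k^\alpha\big)\le20K^{\alpha-1}k .
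\]
Summing Proposition~\ref{prop:local} over this cover and using Lemma~\ref{lem:radial}, we arrive at
\[
\int_{x\neq0}\frac{k\eta}{|x|}\dd\overline b\le\Lambda\int_{x\neq0}\frac{\eta}{|x|}\dd\overline j\le CK^{\alpha-1}\int_{x\neq0}\frac{k\eta}{|x|}\dd\overline b ,
\]
with $C$ independent of $K$. The integral on the left is finite and positive. Since $\alpha<1$, this is a contradiction for large $K$.
\end{proof}

\section{The role of the vorticity}\label{sec:vorticity}

Some assumption on the vorticity is needed for every $\gamma$, and the one in Theorem~\ref{thm:PV} ceases to be sufficient exactly when $\gamma>3$.

\begin{proposition}
For every $\gamma>1$ there is a stationary regular solution on $\R^2$, and on $\T^2$, with $(c,u)\in C^\infty$ and with a vacuum point. If $\gamma>3$, it satisfies $|\omega|\le\Lambda\rho$ for some finite $\Lambda$.
\end{proposition}

\begin{proof}
Let $v(r)$ be smooth, vanishing for $r\ge1/3$, and equal to a positive multiple of $r^{-1}e^{-1/(2r^2)}$ near $r=0$. Set
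\[
u=v(r)\,\theta^\perp,\qquad h(r)=\int_0^r\frac{v(s)^2}{s}\dd s .
\]
This is a stationary solution. Multiplying $v$ by a constant, we arrange that $\rho=1$ for $r\ge1/3$, so the solution can also be extended periodically.

Near the origin $h$ is a multiple of $e^{-1/r^2}$. Hence $c$ is smooth, and $\rho$ is a multiple of $e^{-1/((\gamma-1)r^2)}$. On the other hand, $|\omega|=|v'+v/r|\le Cr^{-4}e^{-1/(2r^2)}$. The quotient $\omega/\rho$ is thus bounded when $\gamma>3$.
\end{proof}

At the other end of the range, Theorem~\ref{thm:Riccati} still gives blowup in finite or infinite time.

\begin{corollary}
Let $d=2$ and $1<\gamma\le3/2$. If a global regular solution has $V_0\neq\emptyset$ and $|\omega_0|\le\Lambda\rho_0$, then there is $c_0>0$ such that for all large $t$
\[
\sup_{[0,t]\times\mathcal D}\rho\ge c_0(\log t)^{2/(3-\gamma)} .
\]
\end{corollary}

\begin{proof}
Let $R$ be the supremum on the left. By \eqref{eq:PV} we have $|\Omega|\le\Lambda R^{(3-\gamma)/2}c$ on $[0,t]$. Theorem~\ref{thm:Riccati} gives $t\le C\exp(C\Lambda R^{(3-\gamma)/2})$.
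\end{proof}

The condition $\gamma>3/2$ entered Section~\ref{sec:averages} through the inequality $\alpha<1$ and through the double integral in \eqref{eq:kinetic}. In both places it reflects only the limited control which the energy gives on concentrations of the density. We have not been able to remove it, but we expect that it is technical.

\begin{conjecture}
Theorem~\ref{thm:PV} holds for all $1<\gamma\le3$.
\end{conjecture}

\end{document}
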